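# The growth exponent of loop-erased random walk on three-dimensional percolation clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that loop-erased random walk on a supercritical percolation cluster of $\mathbb Z^3$ has the same growth exponent $\beta$ as on the full lattice. Almost surely, it takes $n^\beta\exp(O((\log\log n)^2))$ steps to travel a distance $n$. This holds for every supercritical parameter, and also with i.i.d. elliptic conductances on the open bonds. We deduce that the wired spanning forest of the cluster has volume growth exponent $3/\beta$ and spectral dimension $6/(3+\beta)$. The proof is a renormalization argument built on the large-scale regularity theory of Armstrong and Dario.

## 1. Introduction

### 1.1. Motivation and informal summary of results

Erase the loops of a simple random walk on $\mathbb Z^3$ in chronological order, and let $\mathcal L_n$ be the number of steps the resulting infinite path takes to leave the ball of radius $n$. By the work of Shiraishi [Sh] and Li and Shiraishi [LS] (see also [ACHS]), there is an exponent $\beta\in(1,5/3]$ such that
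$$\mathbf P\big[\kappa^{-1}n^\beta\le \mathcal L_n\le \kappa n^\beta\big]\ge 1-C\exp(-c\kappa^{c})\qquad(n,\kappa\ge1).\tag{1.1}$$
Numerically $\beta\approx1.624$, and no formula for it is known.

We ask whether $\beta$ is unchanged when bonds are removed at random. Simulations [DR] indicate that this is so throughout the supercritical phase. Kozma [Ko], who constructed the scaling limit on $\mathbb Z^3$, conjectured that his results extend to percolation clusters. He also listed the growth exponent and universality among the questions left open.

In the plane the exponent is $5/4$ on lattices [Ke, M], and the curve on the cluster converges to $\mathrm{SLE}_2$ [YY]. In three dimensions, Cai, Li and Shiraishi [CLS], following [Ca], recently characterized the scaling limit through the Brownian loop soup. They also announced work with Croydon on universality of the limiting spanning tree. These three-dimensional results concern macroscopic geometry. To our knowledge, the growth exponent on the cluster was not known to exist.

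A scaling limit does not determine this exponent. All scales between $1$ and $n$ contribute to the length. Moreover, the path visits a vanishing proportion of the small cubes, and it might favor those in which its behavior is atypical.

Our approach comes from Armstrong and Dario [AD]. They showed that, above a random minimal scale, the cluster can be replaced by Euclidean space with an *algebraic* error. Such an error is small enough to be iterated over scales. We use this idea twice.

First, we replace the cluster by the full lattice one cube at a time, and couple the two loop-erased walks in a ball of radius $r$ with error $r^{1-c}$ (Sections 3 and 4). It follows that, in most balls, every spanning-tree path has dimension $\beta$ between the scales $r^{1-b}$ and $r$, for some $b>0$. Second, the Lipschitz estimate of [AD] shows that the tree in a ball is almost independent of the tree far outside it, so a long path cannot favor bad balls (Section 5). We then reach the lattice scale in $O(\log\log n)$ steps (Section 6).

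Several ingredients are borrowed. Interpolating between graphs in a random order and counting quasi-loops are Kozma's ideas [Ko], and quasi-loops go back to Schramm [Sc]. The proofs of hittability in [Ko, SS] use cut points. We use instead the straight-run construction of Aizenman and Burchard [AB], who observed that it applies to the Brownian trace. Lemma 4.3 is related to the locality argument of [Ko] and to partial loop-erasure [Cao]. Running Wilson's algorithm from a net is standard [Sc, BM].

### 1.2. Notation and assumptions

The conductances $\mathbf a(e)$ on the bonds of $\mathbb Z^3$ are i.i.d. with values in $\{0\}\cup[\lambda,1]$, where $\lambda>0$ and $\mathbb P[\mathbf a(e)\ne0]>p_c$. The infinite cluster is $\mathscr C$. The walk $X$ jumps along a bond with probability proportional to its conductance. We write $\mathbf P,\mathbf E$ for quenched probabilities and expectations. Constants $C,c>0$ may change from line to line.

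Balls $B(x,r)$ are closed and Euclidean, $B_r=B(0,r)$, and $T_r$ is the exit time from $B_r$. The loop-erasure $\gamma=\mathrm{LE}(X)$ is defined by $\gamma_0=X_0$ and $\gamma_{i+1}=X_{t_i+1}$, where $t_i$ is the time of the last visit to $\gamma_i$.

Paths are identified with polygonal curves, and $|\gamma|$ denotes length. The *distance* between two curves is the uniform distance, minimized over parametrizations. We let $M_t(\omega)$ be the largest number of non-overlapping subcurves of $\omega$ with diameter at least $t$. Cutting $\omega$ each time the current piece reaches diameter $t$ gives $M_t(\omega)$ complete *$t$-pieces* and a remainder. If $\omega$ is the concatenation of $\omega_1,\dots,\omega_k$, then
$$\sum_i M_t(\omega_i)\le M_t(\omega)\le k+\sum_iM_t(\omega_i).\tag{1.2}$$
Also $M_t\ge\lfloor r/t\rfloor M_r$.

The wired spanning forest $\mathcal U$ of $(\mathscr C,\mathbf a)$ is generated by Wilson's algorithm rooted at infinity [BLPS]. Its branch $\gamma^x$ from $x$ to infinity is distributed as the loop-erased walk from $x$.

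### 1.3. Statement of the main results

Here $\beta$ is the exponent in (1.1), and $\mathcal L_n$ now refers to the loop-erased walk on $\mathscr C$ started at $0$.

**Theorem 1 (Growth exponent).** *There is $C<\infty$ such that, with $\Phi(n)=\exp(C(\log\log n)^2)$, the following hold for almost every environment with $0\in\mathscr C$.*

1. *For all large $n$,*
$$\Phi(n)^{-1}n^\beta\le\mathbf E\,|\mathrm{LE}(X[0,T_n])|\le\Phi(n)n^\beta .$$
*The length itself satisfies these bounds with probability tending to one.*
2. *Almost surely, $\Phi(n)^{-1}n^\beta\le\mathcal L_n\le\Phi(n)n^\beta$ for all large $n$.*

**Theorem 2 (Dimensions of the spanning forest).** *Let $V(\ell)$ be the number of vertices within graph distance $\ell$ of $0$ in $\mathcal U$. Let $p_k$ be the probability that simple random walk on $\mathcal U$, started at $0$, is at $0$ at time $k$. Almost surely on $\{0\in\mathscr C\}$,*
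$$V(\ell)=\ell^{3/\beta+o(1)},\qquad p_{2k}=k^{-3/(3+\beta)+o(1)}.$$

These are the exponents found for $\mathbb Z^3$ in [ACHS]. We expect that $\Phi$ can be replaced by a constant in the bounds on the expectation, but we do not prove this.

## 2. Estimates above the minimal scale

We use two results from homogenization. Let $\|\cdot\|_r$ denote the root mean square over $\mathscr C\cap B_r$.

By [AD, Theorem 2] and the gradient estimate stated after it, there is a random variable $\mathcal X$ with a stretched exponential tail and the following properties. For each harmonic polynomial $P$ of degree at most two, there is a harmonic function $u$ on $\mathscr C$ such that
$$\|u-P\|_r\le Cr^{-c}\sup_{B_r}|P|\qquad(r\ge\mathcal X).\tag{2.1}$$
(The homogenized matrix is scalar by symmetry.) If $u$ is harmonic at the interior vertices of $\mathscr C\cap B_R$ and $\mathcal X\le r\le R/2$, then
$$\inf_{\kappa\in\mathbb R}\|u-\kappa\|_r\le C\frac rR\|u\|_R,\qquad \|\nabla u\|_r\le C\|\nabla u\|_R,\tag{2.2}$$
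with gradients taken on open bonds. The distance from $0$ to $\mathscr C$ has an exponential tail [AD, Section 2].

By [DG, Theorem 2], the Green function of $-\nabla\cdot\mathbf a\nabla$ satisfies
$$\big|g(x,y)-c_0|x-y|^{-1}\big|\le C|x-y|^{-3/2}\qquad(|x-y|\ge\mathcal M(y)).\tag{2.3}$$
Here $c_0>0$ is deterministic and $\mathcal M(y)$ has a stretched exponential tail.

Put $\Lambda=\log n$. By stationarity and Borel–Cantelli, there is $h=\Lambda^C$ such that, almost surely for all large $n$, all these random scales are at most $h/10$ at every lattice point of $B_{n^2}$. We fix such an environment and such an $n$. The estimates below apply also to the full lattice, $\mathbf a\equiv1$.

**Lemma 2.1.** *Let $\rho\ge\Lambda^C$ and $B(x,20\rho)\subseteq B_{n^2}$.*

1. *Let $u$ be harmonic at the interior vertices of $\mathscr C\cap B(x,\rho)$, with root mean square $m$ and Dirichlet energy $\mathcal E$ there. For vertices $y,y'$ and open bonds $e$ in $B(x,\rho/2)$,*
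$$|u(y)-u(y')|\le\Lambda^Cm\,\frac{1+|y-y'|}\rho,\qquad|\nabla u(e)|^2\le\Lambda^C\rho^{-3}\mathcal E .$$
2. *If $P$ is a harmonic polynomial of degree at most two with coefficients in $[-1,1]$, some harmonic function is within $\Lambda^C\rho^{-c}$ of $P((\cdot-x)/\rho)$ on $\mathscr C\cap B(x,4\rho)$.*
3. *The walk from $y$ hits $B(x,\rho)$ with probability at most $2\rho/|y-x|$.*
4. *Let $\omega$ be an open path of $\mathscr C$ in $B(x,\rho)$ with diameter at least $\rho/2$. From any vertex of $B(x,\rho)$, the walk hits $\omega$ before leaving $B(x,10\rho)$ with probability at least $\Lambda^{-C}$.*

*Proof.* For (1), apply (2.2) with radii $h$ and $\rho/3$ around each lattice point of $B(x,\rho/2+h)$. The small ball has at most $Ch^3$ vertices, and the cluster has density at least $\Lambda^{-C}$ in the large one. This gives the gradient bound. It also bounds the oscillation on the small ball by $\Lambda^Cm/\rho$. Small balls with neighboring centers share a vertex of $\mathscr C$, so we can chain them.

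For (2), use (2.1) at radius $10\rho$. Suppose the error is at least $\kappa\in[\rho^{-1/2},1]$ at some vertex of $B(x,4\rho)$. By (1), it is at least $\kappa/2$ at $\Lambda^{-C}(\kappa\rho)^3$ vertices. Hence $\kappa^5\le\Lambda^C\rho^{-2c}$.

By (2.3) and the minimum principle, $g(\cdot,v)\ge(1-o(1))c_0/s$ on $B(v,s)$ when $s\ge h$. Take $v\in\mathscr C$ within distance $h$ of $x$. Optional stopping for the supermartingale $g(X_k,v)$ gives (3).

For (4), note that $|\nabla g|\le1/\lambda$ on open bonds, because a unit current flow carries at most one unit on each bond. Each $v$ is joined to the outside of $B(v,h)$ by at most $Ch^3$ open bonds. Thus $g(y,v)\le\Lambda^C/(1+|y-v|)$.

Write $\mathbf P_y[\text{hit }\omega]=\sum_vg(y,v)e_\omega(v)$, where the equilibrium measure $e_\omega$ has total mass $\operatorname{cap}\omega$. Average this identity over $c\rho$ vertices $y\in\omega$ lying in distinct parallel coordinate planes. This gives $\operatorname{cap}\omega\ge\Lambda^{-C}\rho$. The hitting probability is at least $0.4c_0\operatorname{cap}\omega/\rho$ from $B(x,\rho)$. It is at most $0.2c_0\operatorname{cap}\omega/\rho$ from outside $B(x,10\rho)$. Subtracting proves (4). ∎

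**Lemma 2.2 (Localization).** *Let $s\ge\Lambda^C$, $k\ge10$ and $B(y,20k^2s)\subseteq B_{n^2}$. With probability at least $1-C/k$, the loop-erasures of the infinite walk from $y$ and of the same walk stopped on leaving $B(y,k^2s)$ have the same subcurves in $B(y,s)$.*

*Proof.* By Lemma 2.1(3), with this probability the walk does not return to $B(y,s+1)$ after leaving $B(y,ks)$, nor to $B(y,ks)$ after leaving $B(y,k^2s)$. The two loop-erasures then agree until they leave $B(y,ks)$, and neither visits $B(y,s)$ afterwards. ∎

## 3. Hybrid chains and their paths

In this section and the next we work at unit scale. The parameter $\delta$ is small, and constants do not depend on the chains.

### 3.1. Construction and harmonic estimates

**Definition 3.1.** Let $0<\alpha\le1/100$. A Markov chain on a locally finite set $V\subseteq\mathbb R^3$ is *$(\delta,\alpha)$-Brownian* if it leaves $B_4$ almost surely from every state and satisfies the following.

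- **(B1)** Its steps have length at most $\delta^3$, and every ball of radius $\delta^3$ centered in $B_4$ meets $V$.
- **(B2)** Each harmonic polynomial of degree at most two with coefficients in $[-1,1]$ is within $\delta^3$, on $V\cap B_4$, of a function harmonic for the chain in $B_3$.
- **(B3)** If $x\in B_2$, $\rho\in[\delta,1]$, and $u:V\to[0,1]$ is harmonic in $B(x,\rho)$, then $|u(y)-u(y')|\le\delta^{-\alpha}(\delta^3+|y-y'|)/\rho$ on $B(x,\rho/2)$.
- **(B4)** If $x\in B_2$ and $\rho\in[\delta,1/10]$, then the conclusion of Lemma 2.1(4) holds for paths of the chain, with lower bound $\delta^\alpha$.

By Lemma 2.1, there is $c_1>0$ such that, for each fixed $\alpha$, the walk on $(\mathscr C-y)/R$ is $(R^{-c_1},\alpha)$-Brownian whenever $\Lambda^{C(\alpha)}\le R\le n^{3/2}$ and $|y|\le n^{3/2}$.

Fix two $(\delta,\alpha)$-Brownian chains on *sheets* $V^0,V^1$, with initial states $o^0,o^1$ within $\delta^3$ of $0$. Tile space by cubes of side $\varepsilon\ge\delta^{1/100}$, centered at $\varepsilon\mathbb Z^3$. Let $F$ be the union of their faces. The *core* of a cube consists of its points at distance more than $2\delta$ from $F$.

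Given $\xi:\varepsilon\mathbb Z^3\to\{0,1\}$, the *hybrid chain* on the disjoint union $V^0\sqcup V^1$ starts at $o^{\xi(0)}$ and moves as follows. A state of $V^i$ in the core of a cube $z$ with $\xi(z)\ne i$ jumps to a fixed nearest state of $V^{1-i}$. Every other state moves according to the chain of its own sheet. We never follow the chain beyond $B_3$.

Two properties are immediate. While it is in a ball of radius $\delta$, the chain changes sheet at most once. After time zero, every visited state at distance at least $3\delta$ from $F$ lies on the sheet prescribed by its cube. All estimates below are uniform in $\xi$.

**Lemma 3.2.**

1. *Let $G\subseteq B_2$. Let $f$ be classically harmonic in the $2\delta$-neighborhood of $G$, with derivatives of orders one to three bounded by $A$. If $y\in G$ and the stopping time $\sigma$ is at most the exit time from $G$, then $|\mathbf E_yf(X_\sigma)-f(y)|\le CA\delta$.*
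2. *Let $y,z\in B_2$ and $\rho\ge\delta^{1/10}$. The chain from $y$ hits $B(z,\rho)$ before $T_2$ with probability at most $2\rho/|y-z|$. If $\rho,|y-z|\le t/2$ and $B(z,t)\subseteq B_2$, it hits $B(z,\rho)$ before leaving $B(z,t)$ with probability at least $\rho/(2t)$.*

*Proof.* Let $\theta_0=0$, and let $\theta_{k+1}$ be the next exit time from $B(X_{\theta_k},\delta)$. For $P$ as in (B2), use on each sheet the corresponding harmonic function. Along the hybrid chain this gives a martingale, except for an increment $O(\delta^3)$ at a change of sheet. Hence the conditional mean increment of $P(X)$, from $\theta_k$ to any stopping time up to $\theta_{k+1}$, is $O(\delta^3)$.

Applied to linear functions, this shows that $|X_{\theta_k}|^2$ gains at least $\delta^2/2$ per step in conditional mean. So $\mathbf E\,\#\{k:\theta_k<T_2\}\le C\delta^{-2}$. The second-order Taylor polynomial of $f$ at $X_{\theta_k}$ is harmonic, and the remainder is $O(A\delta^3)$. Summing over $k$ proves (1).

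For (2), apply (1) to $f(x)=1/|x-z|$ outside $B(z,\rho)$. The error is at most $C\rho^{-4}\delta\le C\delta^{3/5}$. ∎

### 3.2. Every traced path is hittable

A path is *traced* if each of its steps is a step of $X[0,T_2]$. In particular, loop-erasures of initial segments of $X[0,T_2]$ are traced.

**Proposition 3.3.** *For every $K\ge1$ there are $\eta,a\in(0,1)$ and $C<\infty$ with the following property. Suppose that $\alpha\le a$, that $\delta$ is small, that $\delta^a\le\varepsilon\le t\le\rho\le1/2$, and that $z\in B_1$. Outside an event of probability $C(t/\rho)^K$, every traced path $\omega$ that meets both $B(z,t)$ and the complement of $B(z,\rho)$ satisfies*
$$\sup_{y\in B(z,t)}\mathbf P_y\big[\text{leave }B(z,\rho)\text{ before hitting }\omega\big]\le C(t/\rho)^\eta .$$
*The last probability refers to an independent copy of the chain.*

*Proof.* Let $L$ be a large integer, to be chosen in terms of $K$. Set
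$$\Gamma=\frac{L}{1-1/(8L)},\qquad\ell_i=\rho\Gamma^{-i},\qquad w=\delta^{1/20}.$$
Define $s$ by $\Gamma^s=\sqrt{L(L+1)}$. Since $\Gamma\le L+1/4$, we have $s>1$. Let $J$ and $I$ be the largest indices with $\ell_J\ge t$ and $\ell_I\ge w$. We may assume $J\ge1$ and $a\le1/100$.

*Step 1. A tree of subcurves.* An *arc of size $\ell$* is a subcurve $\pi$ that stays within distance $\ell$ of its starting point $x_0$ and ends at distance $\ell$ from it.

Define $x_{i+1}$ to be the last point of $\pi$ in $B(x_i,\ell/L)$. Stop at the first index $m$ for which the endpoint of $\pi$ is at distance less than $\ell/L$ from $x_m$. Then $\ell<(m+1)\ell/L$, so $m\ge L$. For $i<m$, follow $\pi$ from $x_i$ until it reaches distance $\ell/\Gamma$ from $x_i$. These $m$ arcs are the *children* of $\pi$. They are at mutual distance at least $\ell/(8L^2)$.

Call $\pi$ *straight* if $m=L$. In that case the polygon through $x_0,\dots,x_m$ and the endpoint has length at most $(1+1/L)\ell$. It therefore lies in an ellipsoid whose foci are the ends of $\pi$ and whose minor semi-axis is at most $\ell/\sqrt L$. Consequently, every point of the chord of $\pi$ is within $2\ell/\sqrt L$ of $\pi$.

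For $1\le j\le J$, choose an arc $\pi_j$ of $\omega$ of size $\ell_j$, starting at distance $3\ell_j$ from $z$. We traverse $\omega$ backwards if necessary. Subdivide $\pi_j$ down to size $\ell_I$, and call the final arcs *leaves*. Let $k_j\ge0$ be the largest $k$ such that some descendant of generation $k$ has at least $k/2$ straight proper ancestors.

*Step 2. With high probability, $\sum_jk_j<J$ for every $\omega$.* In this step constants do not depend on $L$. Suppose $S:=\sum_jk_j\ge J$. For each $j$ with $k_j\ge1$, select a descendant realizing $k_j$. Round its starting point to a point $y_j\in\ell_{j+k_j}\mathbb Z^3$.

Consider a straight ancestor of this descendant, of size $\ell_i$. One of the two end quarters of its chord is at distance at least $\ell_i/4$ from the unrounded point. Round the ends of that quarter to $(\ell_i/\sqrt L)\mathbb Z^3$. Along the resulting segment place $n_0=\lfloor\sqrt L/100\rfloor$ equally spaced balls of radius $4\ell_i/\sqrt L$. We call this a *row* with label $(j,i)$.

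The centers in a row are at least five radii apart, and $X$ visits every ball. For large $L$, the row is contained in
$$\{\ell_i/8\le|x-y_j|\le3\ell_i\}\cap\{\ell_j\le|x-z|\le5\ell_j\}.\tag{3.1}$$

We count the possible systems of rows for a given $S$. There are at most $4^S$ choices for $(k_j)$, $(CL^3)^S$ for $(y_j)$, $2^S$ for the labels, and $(CL^3)^S$ for the segments. The total is at most $(CL^6)^S$.

Fix one system. It has $\nu\in[n_0S/2,n_0S]$ disjoint balls. Let $H(D,D')$ be the largest probability of hitting the ball $D'$ before $T_2$ from a state of the ball $D$. Put $\varphi(D)=\ell_i^{-1/2}$ when $D$ belongs to a row with label $(j,i)$. We claim that
$$\sum_{D'\ne D}H(D,D')\varphi(D')\le G\varphi(D),\qquad G=C\log L.\tag{3.2}$$

By Lemma 3.2(2), the row of $D$ contributes at most $(1+\log n_0)\varphi(D)$. A different row $(j',i')$, at distance $d$, contributes at most $\varphi(D)\sqrt{\ell_i\ell_{i'}}/d$. By (3.1), $d\ge\max(\ell_i,\ell_{i'})/16$ if $j'=j$, and $d\ge\max(\ell_j,\ell_{j'})/2$ otherwise. Summing the geometric series gives (3.2).

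All levels $i$ lie in $[1,2S]$, so $\max\varphi/\min\varphi\le\Gamma^S$. Order each set of $m$ visited balls by first visit. The Markov property and (3.2) bound the expected number of such sets by $\nu G^{m-1}\Gamma^S$. If all balls are visited, there are $\binom\nu m\ge(\nu/m)^m$ such sets.

Taking $m=\lfloor\nu/(eG)\rfloor$ bounds the probability of visiting all the balls by $\nu\Gamma^Se^{-m}$. A union bound now gives
$$\mathbf P\Big[\exists\,\omega:\sum_jk_j\ge J\Big]\le\sum_{S\ge J}\big(CL^8e^{-c\sqrt L/\log L}\big)^S\le\Gamma^{-KJ},$$
provided $L$ is large. We fix such an $L$, and from now on constants may depend on it. Outside this event, at least half of the indices satisfy $k_j\le1$. Call these indices *good*.

*Step 3. A measure on the leaves.* For good $j$, give $\pi_j$ mass one and divide the mass of each arc equally among its children. An arc of generation $k$ then has mass at most $C\Gamma^{-sk}$. Put the mass of each leaf at its starting point, and call the resulting measure $\mu$. The separation in Step 1 gives
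$$\mu(B(x,u))\le C(u/\ell_j)^s\qquad(u\ge w).\tag{3.3}$$

Call a leaf *deep* if its starting point is at distance at least $20\ell_I$ from $F$. Consider the cubes of a grid of side $w$ that lie within $30\Gamma w$ of $F$ and are visited before $T_2$. By Lemma 3.2(2), their expected number is at most $C/(\varepsilon w)$, since each of the $C/\varepsilon$ planes contributes $C/w$.

If $a$ is small, this number is at most $w^{-(1+s)/2}$ outside an event of probability $\varepsilon^K\le(t/\rho)^K$. By (3.3), the leaves that are not deep then have total mass at most $Cw^{(s-1)/2}\varepsilon^{-s}\le1/2$.

*Step 4. Hitting the path.* Let $j$ be good, and start an independent chain in $B(z,\ell_j)$. Let $Z$ be the total mass of the deep leaves whose ball $B(x,\ell_I)$ it visits before leaving $B(z,15\ell_j)$. Here $x$ is the starting point of the leaf. Lemma 3.2(2), the Markov property and (3.3) give
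$$\mathbf EZ\ge c\frac w{\ell_j},\qquad\mathbf EZ^2\le C\frac w{\ell_j}\iint\frac{w\,d\mu(x)\,d\mu(x')}{\max(w,|x-x'|)}\le C\Big(\frac w{\ell_j}\Big)^2 .$$
The last inequality uses $s>1$. Thus $Z\ge cw/\ell_j$ with probability at least $c$. On this event, (3.3) shows that the chain visits at least
$$c(\ell_j/w)^{s-1}\ge c\delta^{-(s-1)/40}$$
of these balls.

At such a visit, the chain and the leaf are on the same sheet, inside one core. By (B4), the chain hits the leaf before leaving $B(x,10\ell_I)$ with probability at least $\delta^\alpha$. One such trial visits at most $C$ of the balls. If $a<(s-1)/40$, the probability that all the trials fail tends to zero with $\delta$.

Hence the chain hits $\omega$ before leaving $B(z,15\ell_j)$ with probability at least $c$. Apply this successively at the good indices, from the smallest scale to the largest. The escape probability is at most $(1-c)^{J/2}\le C(t/\rho)^\eta$. ∎

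## 4. Quantitative comparison of loop-erased walks

**Proposition 4.1.** *There is an absolute constant $\alpha>0$ such that the following holds for small $\delta$. Take two $(\delta,\alpha)$-Brownian chains, started within $\delta^3$ of $0$ and stopped on leaving $B_1$. They can be coupled so that their loop-erasures are within distance $\delta^\alpha$ with probability at least $1-\delta^\alpha$.*

Let $\eta$ be the exponent in Proposition 3.3 for $K=14$. Choose $a\le1/1000$ valid for both $K=14$ and $K=140/\eta$, and assume $\alpha\le a$. Set
$$\varepsilon=\delta^a,\qquad r=\varepsilon^{\eta/20},\qquad\mathcal Z=\varepsilon\mathbb Z^3\cap B_{1-2r},\qquad U_z=B(z,5\varepsilon).$$
Write $T=T_1$ and $\gamma=\mathrm{LE}(X[0,T])$ for the hybrid chain. We say that $\gamma$ has a *quasi-loop at $z$* if it leaves $B(z,r)$ between two visits to $U_z$. Let $\pi_z(\xi)$ be the probability of this event.

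### 4.1. Counting quasi-loops

**Lemma 4.2.** *For every $\xi$, we have $\sum_{z\in\mathcal Z}\pi_z(\xi)\le C\varepsilon^{\eta/4}$.*

*Proof.* Put $\rho_*=\varepsilon^{1-\eta/20}$. For a path $\omega$, let $\mathcal Z(\omega)$ be the set of $z\in\mathcal Z$ such that $\omega$ meets $U_z$ and is not contained in $B(z,r/2)$.

Call $\omega$ *hittable* if the following holds for every $z\in\mathcal Z(\omega)$ and every starting state in $U_z$. The chain leaves $B(z,\rho_*)$ before hitting $\omega$ with probability at most $1/2$, and it leaves $B(z,r/2)$ before hitting $\omega$ with probability at most $C\varepsilon^{\eta/2}$. By two applications of Proposition 3.3 and a union bound, all traced paths are hittable outside an event of probability $C\varepsilon^4$. This event contributes at most $C\varepsilon$ to the sum.

Fix a hittable $\omega$ and run the chain from any state. Divide its visits to $\bigcup_{z\in\mathcal Z(\omega)}U_z$ into rounds. A round begins at a visit to some $U_z$ and ends on leaving $B(z,\rho_*)$. It meets at most $C(\rho_*/\varepsilon)^3$ of the balls. The probability that round $k$ begins and that $\omega$ is avoided until $T$ is at most $C2^{-k}\varepsilon^{\eta/2}$. Therefore
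$$\mathbf E\big[\#\{z\in\mathcal Z(\omega):U_z\text{ is visited by time }T\};\ \omega\text{ is avoided until }T\big]\le C\varepsilon^{7\eta/20}.\tag{4.1}$$

Let $\sigma_0=0$, and let $\sigma_{m+1}$ be the next exit time from $B(X_{\sigma_m},r/10)$. Lemma 3.2(1), applied to linear functions, shows that $|X_{\sigma_m}|^2$ gains at least $cr^2$ per step in conditional mean. Thus $\sum_m\mathbf P[\sigma_m<T]\le Cr^{-2}$.

Let $\omega_m$ be $\mathrm{LE}(X[0,\sigma_m])$ stopped just before its first vertex in $X[\sigma_m,\sigma_{m+1}]$. This path is known at time $\sigma_{m+1}$.

Suppose that $i<j<k$, that $\gamma_i,\gamma_k\in U_z$, and that $\gamma_j\notin B(z,r)$. Choose $m$ so that the last-visit time $t_j$ lies in $[\sigma_m,\sigma_{m+1})$. Then $t_i<\sigma_m$ and $t_k\ge\sigma_{m+1}$. Let $l$ be the last index with $t_l<\sigma_m$.

The path $\mathrm{LE}(X[0,\sigma_m])$ begins with $\gamma[0,l+1]$, and $t_{l+1}\in[\sigma_m,t_j]$. Hence $\omega_m=\gamma[0,l]$. Since $|\gamma_{l+1}-\gamma_j|\le r/5$, we have $z\in\mathcal Z(\omega_m)$. Moreover, $X[\sigma_{m+1},T]$ visits $U_z$ and avoids $\omega_m$.

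Apply (4.1) at each time $\sigma_{m+1}\le T$ for which $\omega_m$ is hittable, and sum over $m$. The result is $Cr^{-2}\varepsilon^{7\eta/20}=C\varepsilon^{\eta/4}$. ∎

### 4.2. Changing one cube

Add an artificial initial state, outside every $U_z$, from which the chain jumps to $o^{\xi(0)}$ and to which it never returns. If $\gamma$ avoids $U_z$, let $O_z(\gamma)=\gamma$. Otherwise, let $O_z(\gamma)$ be the pair formed by the part of $\gamma$ before its first visit to $U_z$ and the part after its last visit.

**Lemma 4.3.** *If $\xi$ and $\xi'$ differ only at $z\in\mathcal Z$, then the two laws of $O_z(\gamma)$ are within $C\delta^{1/100}/\varepsilon$ in total variation.*

*Proof. Step 1. Exit distributions.* Let $\sigma$ be the exit time from $B(z,4\varepsilon)$, and let $f:\mathbb R^3\to[0,1]$ be $A$-Lipschitz with $A\ge1$. Let $\bar f$ be the harmonic extension of $f$ from the boundary sphere of this ball. Put
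$$\tilde f(x)=\bar f\big(z+(1-\delta^{1/4})(x-z)\big).$$
On $B(z,4\varepsilon+2\delta)$, the first three derivatives of $\tilde f$ are bounded by $C(\delta^{1/4}\varepsilon)^{-3}$.

Brownian motion started at distance $d$ from the sphere exits with mean square displacement at most $8\varepsilon d$. Hence $|\tilde f-f|\le CA\delta^{1/8}$ at the exit states. Lemma 3.2(1) gives, for either chain,
$$|\mathbf E_yf(X_\sigma)-\tilde f(y)|\le CA\delta^{1/8}\qquad(y\in B(z,\varepsilon)).\tag{4.2}$$
Let $v=\delta^{1/100}$. Apply (4.2) to a cutoff of the $v$-neighborhood of $F$. The Poisson kernel is bounded on $B(z,\varepsilon)$, so $X_\sigma$ lies within $v$ of $F$ with probability at most $Cv/\varepsilon$.

Fix a set of states outside $U_z$. Let $u$ and $u'$ be the probabilities of exiting $U_z$ through this set, for the two chains. Consider the possible values of $X_\sigma$ at distance at least $v$ from $F$. By (B3) at radius $v/2$, any two of them satisfy
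$$|u(x)-u(x')|\le A(\delta^3+|x-x'|),\qquad A=4\delta^{-\alpha}/v .$$
On these states, $u$ is therefore within $A\delta^3$ of the $A$-Lipschitz function $\min\{1,\inf_{x'}(u(x')+A|\cdot-x'|)\}$. By (4.2), the two expectations of $u(X_\sigma)$ differ by at most $Cv/\varepsilon$.

Let $\Delta$ be the supremum of $|u-u'|$ over the states in $B(z,\varepsilon)$. The chains have the same transitions outside this ball. From $X_\sigma$, they return to it before leaving $U_z$ with probability at most $1/2$. Hence $\Delta\le Cv/\varepsilon+\Delta/2$, so $\Delta\le Cv/\varepsilon$. When $z=0$, the same argument bounds $|u(o^{\xi(0)})-u'(o^{\xi'(0)})|$.

*Step 2. Coupling.* Run the chains together until they enter $B(z,\varepsilon)$. Then couple their exit states from $U_z$ optimally, and repeat. Each further return has probability at most $2/5$.

Define the *reduced chain* by replacing each sojourn in $U_z$, between outside states $x$ and $y$, by a single new state $(x,y)$. We regard the new states as belonging to $U_z$. By Step 1, the two reduced chains coincide with probability at least $1-Cv/\varepsilon$.

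*Step 3. Reduction preserves the law of $O_z(\gamma)$.* Let $D$ be the set of non-absorbing states and $G_D$ the Green matrix of the chain. For any finite absorbing Markov chain, and any self-avoiding path $\omega$ from the initial state to an absorbing state,
$$\mathbf P[\gamma=\omega]=p(\omega)\det(G_D|_{\omega\cap D}),\tag{4.3}$$
where $p(\omega)$ is the product of the transition probabilities [LL, Chapter 9].

Fix a value $(\omega^1,\omega^2)$ of $O_z(\gamma)$, and let $E=(\omega^1\cup\omega^2)\cap D$. For a middle part $\zeta$, the determinant in (4.3) factors as $\det(G_D|_E)\det(G_{D\setminus E}|_\zeta)$. Grouping paths by their loop-erasure shows that the sum of $p(\zeta)\det(G_{D\setminus E}|_\zeta)$, over self-avoiding $\zeta$ from $x$ to $y$, is $G_{D\setminus E}(x,y)$. Thus
$$\mathbf P[O_z(\gamma)=(\omega^1,\omega^2)]=p(\omega^1)p(\omega^2)\det(G_D|_E)\,H .$$
Here $H$ is the probability of the following event for the chain started at the end of $\omega^1$. It steps into $U_z$, and it next hits $E\cup D^c$ at the first vertex of $\omega^2$, arriving from $U_z$.

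None of these factors changes under reduction. Neither does (4.3) for paths avoiding $U_z$. Together with Step 2, this proves the lemma. ∎

### 4.3. Proof of Proposition 4.1

*Step 1. Interpolation.* Consider four partitions of space into cubes of side $100r$, shifted by $25kr(1,1,1)$ for $k=0,1,2,3$. Each coordinate of a point $z$ is at distance less than $12r$ from the faces of at most one partition. So every $z\in\mathcal Z$ can be assigned to a partition in which $B(z,r)$ lies inside one cube.

The *itinerary* of a path in a partition is the sequence of cubes containing its vertices, with consecutive repetitions deleted. Paths with the same itinerary are within distance $200r$. If $z$ is assigned to this partition and $\gamma$ has no quasi-loop at $z$, then its itinerary is a function of $O_z(\gamma)$.

Starting from $\xi\equiv0$, we change $\xi$ to $1$ on $\mathcal Z$ in four stages, one for each partition. Within a stage, list its $m$ assigned cubes in a uniformly random order $z_1,\dots,z_m$. Let $\xi_k$ be the configuration after $k$ changes. The total variation distance between the itinerary laws at the two ends of the stage is at most
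$$\sum_{k=1}^m\Big(C\delta^{1/100}/\varepsilon+\pi_{z_k}(\xi_{k-1})+\pi_{z_k}(\xi_k)\Big).$$
Given $\xi_k$, the cube $z_k$ is uniform among $k$ cubes. Given $\xi_{k-1}$, it is uniform among $m-k+1$ cubes. By Lemma 4.2, the average of the sum over all orders is at most
$$C\varepsilon^{-4}\delta^{1/100}+C\varepsilon^{\eta/4}\log(1/\varepsilon).$$
Composing the four couplings, we match the loop-erasures for $\xi\equiv0$ and $\xi=\mathbf 1_{\mathcal Z}$ within distance $800r$, outside an event of probability $\delta^c$.

*Step 2. The boundary layer.* The chain with $\xi=\mathbf 1_{\mathcal Z}$ agrees with the chain on $V^1$ until $\sigma=T_{1-3r}$. It remains to compare $\mathrm{LE}(X[0,\sigma])$ with $\mathrm{LE}(X[0,T])$, for an arbitrary $\xi$.

Start within distance $t\in[3r,2\sqrt r]$ of the unit sphere, and let $x_0$ be the nearest point of the sphere. Put $d(x)=1-x\cdot x_0$. The function
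$$f(x)=3d(x)/\sqrt t+\big(|x-x_0|^2-3d(x)^2\big)/t$$
is harmonic. It is at least $|x-x_0|^2/t$ on $B_1\cap B(x_0,\sqrt t)$, and at most $3\sqrt t$ at the starting point. By Lemma 3.2(1), the chain leaves $B(x_0,\sqrt t)$ by time $T$ with probability at most $C\sqrt t$.

Let $\sigma'=T_{1-2\sqrt r}$. With probability at least $1-Cr^{1/4}$, the path $X[\sigma,T]$ avoids $B_{1-2\sqrt r}$, and $X[\sigma',T]$ has diameter at most $Cr^{1/4}$. The two loop-erasures then agree until they leave $B_{1-2\sqrt r}$, and their remaining vertices belong to $X[\sigma',T]$. So they are within distance $Cr^{1/4}$.

All errors are positive powers of $\delta$ that do not depend on $\alpha$. Decreasing $\alpha$ completes the proof. ∎

## 5. Good balls for the spanning forest

We return to lattice units and to the setting of Section 2. By Proposition 4.1, there is $\alpha_1\in(0,1)$ with the following property. For $\Lambda^C\le R\le n^{3/2}$ and $y\in\mathscr C\cap B_{n^{3/2}}$, consider the walks on $\mathscr C$ and on $\mathbb Z^3$, started at $y$ and stopped on leaving $B(y,R)$. Their loop-erasures can be coupled so that
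$$\mathbf P\big[\text{their distance exceeds }R^{1-\alpha_1}\big]\le R^{-\alpha_1}.\tag{5.1}$$
All centers $x$ in this section lie in $B_{n^{5/4}}$.

**Lemma 5.1.** *Let $\Lambda^C\le t\le r\le n$. There is a set $Y\subseteq\mathscr C\cap B(x,7r)$ of at most $\Lambda^C(r/t)^3$ points such that the following holds with probability at least $1-n^{-100}$. Every simple curve of $\mathcal U$ in $B(x,5r)$ is a concatenation of at most two curves of diameter at most $t/2$ and at most two subcurves of branches $\gamma^y$, $y\in Y$, possibly reversed.*

*Proof.* Let $Y$ be $s$-dense in $B(x,6r)$, where $s=t\Lambda^{-C'}$. Begin Wilson's algorithm with $Y$. Every ball $B(z,3s)$ with $z\in B(x,6r)$ contains a path of diameter at least $3s/2$ from these branches. By Lemma 2.1(4), a walk from $z$ hits it before moving a distance $30s$ with probability at least $\Lambda^{-C}$.

A walk from $v\in B(x,5r+1)$ therefore travels a distance $t/4$ without hitting the branches with probability at most $\exp(-c\Lambda^{C'-C})$. Choose $C'$ large and take a union bound over $v$. Finally, a simple curve in $\mathcal U$ first follows the orientation towards infinity and then goes against it. Each of these two parts is a subcurve of some $\gamma^v$. ∎

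Set $b=\alpha_1/300$. For a scale $r$, write
$$q=r^b,\qquad t=r/q .$$
Let $A(x,r)$ be the family of bond sets that contain a simple curve $\omega\subseteq B(x,2r)$ such that
$$M_t(\omega)>\Lambda^{C_1}q^\beta,\qquad\text{or}\qquad\operatorname{diam}\omega\ge r\ \text{ and }\ M_t(\omega)<\Lambda^{-C_1}q^\beta .$$
This is an *increasing* event, and it depends only on the bonds in $B(x,2r+1)$.

**Proposition 5.2.** *If $C_1$ is large and $\Lambda^C\le r\le n$, then $\mathbf P[\mathcal U\in A(x,r)]\le q^{-20}$.*

*Proof.* Take $Y$ from Lemma 5.1 and fix $y\in Y$. First consider the spanning forest of the full lattice. Apply (1.1), with $\kappa=\Lambda^C$, to the branches from all vertices of $B(y,11r)$ and to all integer radii up to $30r$. The continuation of $\gamma^y$ from any of its vertices is such a branch.

Thus, outside an event of probability $n^{-100}$, every subcurve of $\gamma^y$ in $B(y,10r)$ with diameter $d$ has length at most $\Lambda^C(1+d)^\beta$. If $d\ge t/2$, its length is also at least $\Lambda^{-C}d^\beta$. Comparing the length of a subcurve with the lengths of its pieces gives
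$$M_{t/2}\le\Lambda^Cq^\beta,\qquad\text{and}\qquad M_{2t}\ge\Lambda^{-C}q^\beta\ \text{ if }d\ge r/4 .\tag{5.2}$$

Apply Lemma 2.2 on both graphs, with $s=10r$ and $k=q^{30}=r^{\alpha_1/10}$. Apply (5.1) with $R=k^2s$, noting that $R^{1-\alpha_1}\le t/10$. Outside an event of probability $Cq^{-30}$, every subcurve $\omega\subseteq B(x,2r)$ of the cluster branch from $y$ is within distance $t/10$ of a subcurve $\omega'\subseteq B(y,10r)$ of the lattice branch.

Since $M_{2t}(\omega')\le M_t(\omega)\le M_{t/2}(\omega')$, the bounds (5.2) transfer to $M_t(\omega)$. The lower bound applies when $\operatorname{diam}\omega\ge r/3$.

Take a union bound over the $\Lambda^Cq^3$ points of $Y$. Lemma 5.1 and (1.2) extend the bounds to all curves of $\mathcal U$ in $B(x,2r)$. For the lower bound, note that if such a curve has diameter at least $r$, then one of its two branch parts has diameter at least $r/3$. ∎

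The next lemma prevents the loop-erased walk from favoring bad balls.

**Lemma 5.3.** *Let $\gamma$ be the loop-erasure of the walk from $y$, stopped on leaving a finite set $D\subseteq\mathscr C$. Then $\mathbf P[\gamma\in A(x,r)]\le\mathbf P[\mathcal U\in A(x,r)]$. Moreover, if $\Lambda^C\le10r\le\rho\le n$, then*
$$\mathbf P[\gamma\in A(x,r)]\le\Big(\mathbf P[\mathcal U\in A(x,r)]+\Lambda^C(r/\rho)^3\Big)\,\mathbf P[\gamma\text{ meets }B(x,\rho)].$$

*Proof.* We recall two facts from [BLPS] and [Ly, Theorem 6.2]. The weighted spanning tree of a finite network is the determinantal measure associated with the space of weighted gradients $\sqrt{\mathbf a}\,\nabla f$. An inclusion between two such spaces implies stochastic domination between the measures.

Realize $\gamma$ as the path from $y$ to the root in the spanning tree $\mathcal T$ of $D$ with wired complement. Then $\mathcal T$ is dominated by $\mathcal U$, which proves the first claim.

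Let $E$ be the set of bonds of $\mathscr C$ in $B(x,\rho)$. On $E$, consider the free measure $\mathbf P^{\rm f}$, associated with all functions, and the wired measure $\mathbf P^{\rm w}$, associated with functions vanishing at the boundary vertices. The law of $\mathcal U\cap E$ dominates $\mathbf P^{\rm w}$.

The path $\gamma$ uses a bond of $E$ exactly when $y$ is not connected to the root in $\mathcal T\setminus E$. This event is determined by $\mathcal T\setminus E$. Given $\mathcal T\setminus E$, the set $\mathcal T\cap E$ is the spanning tree of a network obtained from $E$ by identifying vertices. Its law is therefore dominated by $\mathbf P^{\rm f}$. Hence
$$\mathbf P[\gamma\in A(x,r)]\le\mathbf P^{\rm f}[A(x,r)]\;\mathbf P[\gamma\text{ meets }B(x,\rho)].$$

The orthogonal complement of the wired space in the free space consists of the weighted gradients of functions harmonic at the interior vertices. The probability that a bond is present is a diagonal entry of the corresponding projection. So, for $e\subseteq B(x,2r+1)$, Lemma 2.1(1) gives
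$$\mathbf P^{\rm f}[e\text{ present}]-\mathbf P^{\rm w}[e\text{ present}]=\sup_{u\text{ harmonic}}\frac{\mathbf a(e)|\nabla u(e)|^2}{\sum_{e'\in E}\mathbf a(e')|\nabla u(e')|^2}\le\Lambda^C\rho^{-3}.$$
In a monotone coupling, the free and wired samples therefore differ in $B(x,2r+1)$ with probability at most $\Lambda^C(r/\rho)^3$. This proves the second claim. ∎

## 6. Iteration over scales

Put $W=W(n)=\exp(C_2(\log\log n)^2)$, with $C_2$ chosen below.

**Proposition 6.1.** *Let $y\in\mathscr C\cap B_{10n}$ and $n\le N\le nW$. Let $\gamma$ be the loop-erasure of the walk from $y$, stopped on leaving $B(y,N)$. Then $\mathbf E|\gamma|\le W^Cn^\beta$. With probability at least $1-W^{-1}$, every subcurve of $\gamma$ with diameter at least $n$ has length at least $W^{-C}n^\beta$.*

*Proof.* Let $t_k=n^{(1-b)^k}$, and let $K$ be the first index with $t_K<W^{10/b}$. Then $K\le C\log\log n$. For $k<K$ we write $r=t_k$, $t=t_{k+1}$ and $q=r^b\ge W^{10}$.

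The powers of $\Lambda$ below do not depend on $C_2$. We choose $C_2$ so large that the factors $\Lambda^{CK}$ arising below are at most $W$.

*Step 1. Few pieces start in each cube.* Fix $u\in\{t_0,\dots,t_K\}$ and a cube with center $x$ from a grid of side $u/100$. A subcurve of diameter at least $u$ that starts in this cube crosses from $B(x,u/50)$ to the outside of $B(x,u/3)$. Successive crossings by $\gamma$ give successive crossings by the walk. By Lemma 2.1(3), each return of the walk has probability at most $1/2$.

Thus there is an event $\mathcal G$, of probability at least $1-n^{-100}$, on which the following holds for all these scales and cubes. Any family of non-overlapping subcurves of $\gamma$ with diameter at least $u$ has at most $\Lambda^2$ members starting in the cube.

The complement of $\mathcal G$ is negligible in the expectations below, because $|\gamma|\le CN^3$. In particular, $\mathbf EM_n(\gamma)\le C\Lambda^2W^3$.

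*Step 2. Few bad balls are visited.* Let $\mathcal N_r$ be the number of $x\in r\mathbb Z^3$ such that $\gamma\in A(x,r)$. We claim that
$$\mathbf E\mathcal N_r\le\Lambda^Cq^{-4}\,\mathbf EM_r(\gamma).\tag{6.1}$$
Set $\rho=q^4r$.

Suppose first that $\rho\le n$. Proposition 5.2 and Lemma 5.3 give
$$\mathbf P[\gamma\in A(x,r)]\le\Lambda^Cq^{-12}\,\mathbf P[\gamma\text{ meets }B(x,\rho)].$$
The number of $x\in r\mathbb Z^3$ for which $\gamma$ meets $B(x,\rho)$ is at most $Cq^{12}(M_\rho(\gamma)+1)$. Since $1\le M_\rho(\gamma)\le Cq^{-4}M_r(\gamma)$, we obtain (6.1).

If $\rho>n$, there are at most $C(N/r)^3\le CW^3q^{12}$ relevant centers. The first claim of Lemma 5.3 then gives $\mathbf E\mathcal N_r\le CW^3q^{-8}\le q^{-4}$. This proves (6.1), since $M_r(\gamma)\ge1$.

*Step 3. The upper bound.* Cut a subcurve $\omega$ of $\gamma$ into $r$-pieces and a remainder. Assign each of them to a point $x\in r\mathbb Z^3$ nearest to its starting point, so that it lies in $B(x,2r)$. Call it *bad* if $\gamma\in A(x,r)$.

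On $\mathcal G$, there are at most $C\Lambda^2\mathcal N_r$ bad pieces, and every piece satisfies $M_t\le C\Lambda^2q^3$. By (1.2), on $\mathcal G$,
$$M_t(\gamma)\le(M_r(\gamma)+1)(\Lambda^{C_1}q^\beta+1)+C\Lambda^4q^3\mathcal N_r,\tag{6.2}$$
$$M_t(\omega)\ge\big(M_r(\omega)-C\Lambda^2\mathcal N_r\big)\Lambda^{-C_1}q^\beta .\tag{6.3}$$
Combining (6.1) and (6.2) gives $\mathbf EM_t(\gamma)\le\Lambda^Cq^\beta\,\mathbf EM_r(\gamma)$. By iteration,
$$\mathbf EM_{t_k}(\gamma)\le W^5(n/t_k)^\beta\qquad(k\le K).\tag{6.4}$$
Since $\gamma$ is self-avoiding, each $t_K$-piece has length at most $Ct_K^3\le W^C$. This proves the bound on $\mathbf E|\gamma|$.

*Step 4. The lower bound.* By (6.1), (6.4) and Markov's inequality, with probability at least $1-W^{-1}$ the event $\mathcal G$ holds and
$$\mathcal N_{t_k}\le W^{-2}(n/t_k)^\beta\qquad\text{for all }k<K.$$
On this event, let $\omega$ be any subcurve of diameter at least $n$. We show by induction that
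$$M_{t_k}(\omega)\ge(2\Lambda^{C_1})^{-k}(n/t_k)^\beta .$$
This is true for $k=0$. The right side is at least $W^{-1}(n/t_k)^\beta$, so the subtracted term in (6.3) is at most half of $M_{t_k}(\omega)$. This gives the next case. Finally, $|\omega|\ge M_{t_K}(\omega)\ge W^{-C}n^\beta$. ∎

*Proof of Theorem 1.* Part (1) is Proposition 6.1 with $N=n$, together with Markov's inequality.

For the infinite path, apply Lemma 2.2 with $s=20n$ and $k^2=W/20$, and Proposition 6.1 with $N=nW$. For each $y\in\mathscr C\cap B_{10n}$, the following holds outside an event of probability $CW^{-1/2}$:

> **(6.5)** The part of $\gamma^y$ in $B(y,20n)$ has total length at most $W^Cn^\beta$. Each of its subcurves in this ball with diameter at least $n$ has length at least $W^{-C}n^\beta$.

The quantities $W(2^j)^{-1/4}$ are summable in $j$. Borel–Cantelli and the monotonicity of $\mathcal L_n$ give (2). ∎

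## 7. Volume growth and spectral dimension

*Proof of Theorem 2. Step 1. Distance and resistance.* Apply Lemma 5.1 with $x=0$ and $t=r=n$, so that $|Y|\le\Lambda^C$. Almost surely, for all large dyadic $n$, its conclusion holds and (6.5) holds for every $y\in Y$.

Let $\mathcal S$ be the set of bonds of these branches in $B_{5n}$. Then $|\mathcal S|\le W^Cn^\beta$. Every simple path in $\mathcal U$ from $0$ to the outside of $B_{4n}$ contains a branch subcurve of diameter at least $n$. It therefore uses at least $W^{-C}n^\beta$ bonds of $\mathcal S$. This gives $V(\ell)\le\ell^{3/\beta+o(1)}$.

Let $f(v)$ be the number of bonds of $\mathcal S$ on the path from $0$ to $v$. Its Dirichlet energy for unit conductances is at most $|\mathcal S|$. The Dirichlet principle, applied to a truncation of $f$, gives
$$R_{\rm eff}^{\mathcal U}(0,B_{4n}^c)\ge\frac{(W^{-C}n^\beta)^2}{|\mathcal S|}\ge n^{\beta-o(1)}.\tag{7.1}$$

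*Step 2. Volume from below.* Fix a small $\kappa>0$, and generate $\gamma^0$ first. With probability at least $1-Cn^{-\kappa}$, its walk does not return to $B_{2n^{1-\kappa}}$ after leaving $B_n$.

Apply Proposition 3.3 to the cluster rescaled by $n$, with $\xi\equiv0$, $K=1$, $\varepsilon=t=n^{-2\kappa}$ and $\rho=n^{-\kappa}$. For each $v\in\mathscr C\cap B_{n^{1-2\kappa}}$, outside an event of probability $Cn^{-c\kappa}$, the branch $\gamma^v$ joins $\gamma^0$ before leaving $B_{n^{1-\kappa}}$. On the no-return event, the junction precedes the first exit of $\gamma^0$ from $B_n$.

By (6.5), the distance from $v$ to $0$ in $\mathcal U$ is then at most $W^Cn^\beta$, except with probability $CW^{-1/2}$. By Markov's inequality and Borel–Cantelli, at least half of these vertices $v$ satisfy this bound, for all large dyadic $n$. There are at least $\Lambda^{-C}n^{3-6\kappa}$ of them. Letting $\kappa\to0$ gives $V(\ell)\ge\ell^{3/\beta-o(1)}$.

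*Step 3. The return probability.* On any infinite graph of bounded degree,
$$p_{2k}\le C/V(\ell)+C\ell/k\qquad(k,\ell\ge1);$$
this is the standard resistance bound of [BCK]. Taking $\ell=k^{\beta/(3+\beta)}$ gives the upper bound on $p_{2k}$. It also shows that the expected number of visits to $0$ up to time $k$ is at most $k^{\beta/(3+\beta)+o(1)}$.

By (7.1), each excursion from $0$ leaves $B_{4n}$ with probability at most $n^{-\beta+o(1)}$. Choose a dyadic $n$ comparable to $k^{1/(3+\beta)+\kappa}$. With probability tending to one, the walk then stays in $B_{4n}$ up to time $k$. Reversibility and the Cauchy–Schwarz inequality give $p_{2k}\ge cn^{-3}$. Letting $\kappa\to0$ completes the proof. ∎
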